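\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\usepackage{enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}

\newcommand{\Op}{\mathrm{Op}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\supp}{\mathrm{supp}\,}
\newcommand{\U}{\mathcal{U}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\jo}{\langle\omega\rangle}

\title[Spherical averages in variable negative curvature]{On the pointwise ergodic theorem for spheres in variable negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the averages of an $L^p$ function over large geodesic spheres, with respect to area, on a closed negatively curved manifold of dimension $n\geq 2$. When the curvature is strictly $1/4$-pinched we prove a maximal inequality and almost everywhere convergence in the optimal range $p>n/(n-1)$. We also show that without pinching convergence can fail for any prescribed finite $p$, and that for surfaces the constant $1/4$ cannot be improved. If area is replaced by visual measure then no pinching is needed.
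\end{abstract}

\maketitle

\section{Introduction}

This paper is about spherical averages on a closed Riemannian manifold $(M,g)$ of dimension $n$ and negative curvature. To form them one lifts a function to the universal cover and takes its mean value over the sphere of radius $t$ about a point. The question is whether these mean values converge for almost every centre as $t\to\infty$ when the function is merely in $L^p$. Since spheres have measure zero, this is already delicate in Euclidean space. There the supremum over all radii is bounded on $L^p$ exactly when $p>n/(n-1)$, by the theorems of Stein \cite{Stein} for $n\geq3$ and Bourgain \cite{Bourgain} for $n=2$. The corresponding ergodic theorems for actions of $\mathbb{R}^n$ are due to Jones \cite{Jones} and Lacey \cite{Lacey}. See \cite{Roncal} for a recent account of the Euclidean theory.

In negative curvature the known results for $L^p$ functions rely on symmetry. Nevo \cite{Nevo} and Nevo and Stein \cite{NevoStein} proved the pointwise ergodic theorem for spheres for actions of $SO(n,1)$ with $n\geq3$, and this gives convergence for $p>n/(n-1)$ on closed hyperbolic manifolds. Maximal inequalities on rank one symmetric spaces can be found in \cite{ElKohen,Ionescu,DakshiPusti}. All of these works use estimates for spherical functions, which are not available when the curvature varies.

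For variable curvature two kinds of result exist. For radii below the injectivity radius the maximal inequality was proved by Sogge and Stein \cite{SoggeStein} and by Sogge \cite{Sogge}. For large radii the work of Margulis \cite{Margulis} gives convergence for continuous functions (see also \cite{Knieper,Roblin}). We do not know of an almost everywhere result for $L^p$ functions and large radii outside the locally symmetric case. There is also reason for caution, since on simply connected manifolds of variable negative curvature even the maximal function for balls can be unbounded for some $p>1$ \cite{Stromberg}.

Our approach starts from the classical description of a spherical mean as a pull-back to the unit sphere bundle, followed by the geodesic flow and an integration over the fibres (see \cite{Sunada}). The middle factor is a transfer operator, and we use several ideas from the study of such operators which followed the work of Dolgopyat \cite{Dolgopyat} and Liverani \cite{Liverani}. Localising near the line spanned by the contact form, and gaining there the square root of the unstable Jacobian, is the method of Tsujii \cite{Tsujii}, Nonnenmacher and Zworski \cite{NZ}, and Faure and Tsujii \cite{FT}. Letting the flow act on forms in order to avoid non-smooth weights is as in \cite{GLP}. For surfaces we also use the route from local smoothing to circular maximal estimates \cite{MSS}, and from decoupling to local smoothing \cite{Wolff,BHS}.

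We prove two main results. Let $h$ be the topological entropy of the geodesic flow, and let $\chi$ be the largest exponential growth rate of its unstable Jacobian. Theorem~\ref{mainthm} states that if $\chi<2h$, which is the case for strictly $1/4$-pinched metrics, then the maximal inequality and almost everywhere convergence hold for all $n\geq2$ and $p>n/(n-1)$. For averages with respect to visual measure it gives the same conclusions for every negatively curved metric. Theorem~\ref{failthm} shows that some hypothesis is necessary for averages with respect to area: a single strongly unstable closed geodesic produces an $L^p$ function whose averages diverge at every point. In particular the theorem of Nevo and Stein does not extend to all negatively curved manifolds for any finite $p$. On surfaces the range $p>2$ is valid when $\chi<2h$ and invalid when $\chi>2h$.

\section{Preliminaries}

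Here we fix notation, collect the geometric facts we need about large spheres, and rewrite the averages on the unit sphere bundle. The following is in force everywhere.

\begin{assumption}\label{basic}
$(M,g)$ is a smooth, closed, connected Riemannian manifold of negative sectional curvature and dimension $n=d+1\geq2$.
\end{assumption}

\noindent Theorems~\ref{mainthm} and \ref{failthm} are unaffected by rescaling $g$ or passing to a double cover. In the proofs we therefore suppose that $M$ is oriented and has injectivity radius greater than $10$.

Write $M=\Gamma\backslash\widetilde M$, and regard functions on $M$ as $\Gamma$-invariant functions on the universal cover $\widetilde M$. In polar coordinates $y=\exp_x(tv)$ the volume element of $\widetilde M$ is $\Theta(x,y)\,dt\,dv$, and $\Theta(x,y)=\Theta(y,x)$.

\begin{definition}
{\bf (Spherical averages)} Fix $a\in\{0,1\}$. For $t>0$ let
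\[
R_tf(x)=\int_{S_xM}f(\exp_xtv)\,\Theta(x,\exp_xtv)^a\,dv,\qquad \A_tf=\frac{R_tf}{R_t1}.
\]
We call $\A_tf$ the area average if $a=1$ and the visual average if $a=0$.
\end{definition}

\noindent The two averages agree in constant curvature. The next two lemmas are well known in substance, and we include the short proofs.

\begin{lemma}\label{smooth}
On the set where $\dist(x,y)\geq1$, each covariant derivative of positive order in $y$ of the functions $\dist(x,y)$ and $\log\Theta(x,y)$ is bounded. The same holds for derivatives in $x$.
\end{lemma}

\begin{proof}
Let $r=\dist(x,\cdot)$ and $U=\nabla^2r$. By comparison, $0<c\leq U\leq C$ on $(\nabla r)^\perp$ when $r\geq1$. We have
\[
|\nabla r|^2=1,\qquad \langle\nabla r,\nabla\log\Theta\rangle=\mathrm{tr}\,U .
\]
We bound $T=\nabla^kr$ for $k\geq3$, and afterwards $T=\nabla^k\log\Theta$ for $k\geq1$, by induction on $k$. Differentiating the relevant equation $k-1$ times bounds the components of $T$ which have a radial entry. Differentiating $k$ times gives
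\[
\nabla_{\nabla r}T+\sum_{j=1}^kT(\cdot,\dots,U\cdot,\dots,\cdot)=O(1),
\]
with $U$ in the $j$th entry. So the tangential part $T'$ of $T$ satisfies $\partial_r|T'|\leq-c|T'|+C$. It is bounded at $r=1$ because $M$ is compact, and hence it is bounded for all $r\geq1$. The last statement follows by symmetry.
\end{proof}

The counting theorem of Margulis \cite{Margulis}, in the form given in \cite{Roblin}, says that there is a positive continuous function $c_M$ on $M$ such that for all $x,y\in\widetilde M$
\begin{equation}\label{count}
\lim_{t\to\infty}e^{-ht}\,\#\{\gamma\in\Gamma:\ \dist(x,\gamma y)\leq t\}=c_M(x)c_M(y).
\end{equation}
Let $m_a$ be the probability measure on $M$ proportional to $c_M(y)^a\,dy$.

\begin{lemma}\label{shell}
For $t\geq1$ we have $C^{-1}e^{aht}\leq R_t1\leq Ce^{aht}$. For $t\geq3$ and all $x$
\begin{equation}\label{shellest}
\int_{t-1}^{t+1}R_s|f|(x)\,ds\leq Ce^{aht}\|f\|_{L^1(M)}.
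\end{equation}
If $f$ is continuous, then $\A_tf(x)\to\int f\,dm_a$ for every $x$.
\end{lemma}

\begin{proof}
The first claim is trivial for $a=0$. The count in \eqref{count} is $O(e^{ht})$ uniformly in $x$ and $y$, as one sees by moving both points a bounded distance. So for $a=1$ and continuous $f$ dominated convergence gives
\begin{equation}\label{ball}
e^{-ht}\int_0^tR_sf(x)\,ds\to c_M(x)\int_Mc_Mf\,dy .
\end{equation}
Thus balls of radius $t\geq1$ have volume comparable to $e^{ht}$, uniformly in the centre. Since $c\leq\partial_t\log\Theta\leq C$ for $t\geq1$, the same is true of the area of spheres.

The left side of \eqref{shellest} is the integral over $M$ of $|f(y)|$ times the sum of $\Theta(x,\gamma y)^{a-1}$ over those $\gamma$ with $|\dist(x,\gamma y)-t|\leq1$. The unit balls about the points $\gamma y$ are disjoint. By Lemma~\ref{smooth} the sum is therefore at most $C\int_{t-2}^{t+2}R_s1(x)\,ds$, and \eqref{shellest} follows.

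Now let $f$ be continuous. If $a=1$, then $e^{-ht}R_tf(x)$ is uniformly continuous for $t\geq1$, and so \eqref{ball} forces it to converge to $hc_M(x)\int c_Mf$. Dividing by the same limit for $f=1$ gives the claim. If $a=0$, then $\A_tf\to\int f\,dm_0$ weakly because the geodesic flow is mixing \cite{Anosov}. Asymptotic rays from $x$ and $x'$ stay within $\dist(x,x')$ of each other. Also, by absolute continuity of the weak stable foliation \cite{Anosov}, the visual measures of $x$ and $x'$ at infinity are close in total variation when $x$ and $x'$ are close. So the functions $\A_tf$ are equicontinuous, and they converge uniformly.
\end{proof}

Let $\pi:SM\to M$ be the unit sphere bundle with its Liouville measure, $\phi_t$ the geodesic flow, $X$ its generator, and $\alpha$ the contact form. A vector in $\HH=\ker\alpha$ is the Cauchy data $(J,J')$ of a normal Jacobi field. We put
\[
\rho^2=|J|^2+|J'|^2,\qquad Q=\langle J,J'\rangle,
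\]
so that $\rho$ is the Sasaki norm and $|Q|\leq\rho^2/2$. Since the curvature is negative, the Jacobi equation gives
\begin{equation}\label{Qdot}
\frac{d}{dt}Q\geq c\rho^2 .
\end{equation}
The map $D\phi_t:\HH_y\to\HH_{\phi_ty}$ preserves $d\alpha$, and so its singular values are $\sigma_1^{\pm1},\dots,\sigma_d^{\pm1}$ with all $\sigma_i\geq1$. Define
\[
\Lambda_t(y)=\sigma_1\cdots\sigma_d=\big\|{\wedge}^dD\phi_t|_{\HH_y}\big\|,\qquad \chi=\lim_{t\to\infty}\frac1t\log\max_{SM}\Lambda_t .
\]
As $\Lambda_t$ is comparable to the unstable Jacobian, $\chi$ is the maximum over ergodic measures of the sum of the positive Lyapunov exponents. Our positive results use the following hypothesis.

\begin{assumption}\label{pinch}
Either $a=0$, or $a=1$ and $\chi<2h$.
\end{assumption}

\noindent If the sectional curvatures lie in $(-4,-1]$, then $h\geq d$ and $\chi<2d$, and so Assumption~\ref{pinch} holds. The assumption will only be used through the existence of $\beta>0$ such that
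\begin{equation}\label{beta}
\Lambda_t^{a-1/2}\leq Ce^{(ah-\beta)t},\qquad t\geq0 .
\end{equation}
For $a=0$ this is true because $\Lambda_t$ grows exponentially, uniformly on $SM$.

Let $E=\wedge^{ad}\HH$, identified with its dual by the Sasaki metric. The flow acts on distributional sections of $E$ by push-forward,
\[
(\U_tu)(\phi_ty)=(\wedge^{ad}D\phi_t)\,u(y),
\]
and the norm of $\U_t$ on each Sobolev space grows at most exponentially. If $a=0$ let $e_0=\varsigma=1$. If $a=1$ let $e_0$ be the oriented unit $d$-vector tangent to the fibres of $\pi$, and let $\varsigma$ be the restriction to $\HH$ of $\iota_X\pi^*\mathrm{vol}_g$.

\begin{definition}
{\bf (Leaves)} A leaf is a distributional section $\mu=e\,\delta_S$ of $E$, where $S\subset SM$ is a Legendrian submanifold with $Q\geq0$ on $TS$, $\delta_S$ is its area measure, and $e\in C_c^\infty(S;E)$. A family of leaves is bounded if the supports are covered by a bounded number of charts which flatten $S$, and these charts, their inverses and the sections $e$ are bounded in every $C^k$ norm.
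\end{definition}

\noindent The fibres give a bounded family of leaves $\mu_x=e_0\,\delta_{S_xM}$. Writing $f$ also for $f\circ\pi$, we have for real $f$ and $f_1$
\begin{equation}\label{factor}
R_tf(x)=\langle\U_t\mu_x,f\varsigma\rangle,\qquad \int_Mf_1R_tf\,dx=\langle\U_t(f_1e_0),f\varsigma\rangle .
\end{equation}

We describe a covector $\zeta\in T^*SM$ by $\omega=\zeta(X)$ together with the vector $(J,J')\in\HH$ which is dual to $\zeta|_\HH$ under $d\alpha$. Thus $\rho$ and $Q$ become functions on $T^*SM$. The lift $\Phi_t$ of $\phi_t$ to $T^*SM$ preserves $\omega$ and moves $(J,J')$ by the Jacobi equation. The conormal bundle of a Legendrian submanifold $S$ is given by $(J,J')\in TS$.

Let $\lambda$ be a large parameter, fix $0<\epsilon<1/4$, and set
\[
\hbar=\lambda^{-1},\qquad\kappa=\hbar^{1/2-\epsilon}.
\]
By a symbol we mean an $\hbar$-dependent, possibly matrix valued, function on $T^*SM$ with
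\[
|\partial_y^i\partial_\zeta^jb|\leq C_{ij}\kappa^{-|i|-|j|}\langle\zeta\rangle^{-|j|}.
\]
We fix a semiclassical quantisation $\Op$ with $\Op(1)=1$, and use the standard calculus for this class (see \cite[\S3.1]{DG} and \cite{Zworski}). The operators $\Op(b)$ are uniformly bounded on the semiclassical Sobolev spaces $H^N_\hbar$. Products, adjoints, and conjugates by $\U_s$ with $s$ bounded are again of this form, modulo smoothing operators of size $O(\hbar^\infty)$. The new symbol may be taken with support in the intersection of the supports, the same support, and the transported support respectively.

All distributions, sets and times below may depend on $\hbar$. Estimates proved for every such choice are then automatically uniform. We call $u$ \emph{tempered} if $\|u\|_{H^{-N}}=O(\hbar^{-N})$ for some $N$, and \emph{negligible} if $\|u\|_{H^N}=O(\hbar^N)$ for all $N$. Both properties are preserved by $\U_t$ when $t=O(\log\lambda)$.

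\begin{definition}
{\bf (Carriers)} A tempered $u$ is carried by a closed set $\Omega\subset T^*SM$ if $\Op(b)u$ is negligible for every symbol $b$ whose support is disjoint from $\Omega$ for each $\hbar$.
\end{definition}

Finally we introduce a localisation in the frequency dual to $t$. Let $\eta\in C_c^\infty(-1,1)$ and $\psi\in\mathcal S(\mathbb R)$ be real, with $\hat\psi$ supported in $\{1/2\leq|\tau|\leq2\}$, and put
\begin{equation}\label{kernel}
k_\lambda(s)=\eta(s)\lambda\psi(\lambda s),\qquad \K=\int k_\lambda(s)\,\U_s\,ds,\qquad R_{t,\lambda}=\int k_\lambda(s)R_{t+s}\,ds .
\end{equation}

\begin{lemma}\label{carry}
\begin{enumerate}[(i)]
\item If $u$ is carried by $\Omega$, then $\Op(b)u$ is carried by $\Omega\cap\supp b$, and for bounded $s$ the section $\U_su$ is carried by $\Phi_s(\Omega)$.
\item A leaf taken from a bounded family is carried by $N^*S$, and hence by $\{Q\geq0\}$. If $e$ is a fixed smooth section of $E$ and $\|f\|_{L^2(M)}\leq1$, then $fe$ is carried by $\{Q=0\}$.
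\item If $u$ is tempered, then $\K u$ is carried by $\{1/3\leq|\omega|\leq3\}\cup\{\rho\geq\jo\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is immediate from the calculus. For (ii) take coordinates in which $S=\{y''=0\}$. By stationary phase
\[
\Op(b)\mu=(2\pi\hbar)^{-n}\int e^{iy''\cdot\zeta''/\hbar}\,\tilde b(y',\zeta'')\,d\zeta'',
\]
where $\tilde b$ has an expansion whose terms are linear in the derivatives of $b$ on $N^*S$. The $N$th remainder is $O((\hbar/\kappa^2)^N\langle\zeta''\rangle^{-N})$, with a loss of $\kappa^{-1}$ for each derivative. If $\supp b$ misses $N^*S$ all the terms vanish, and so $\Op(b)\mu$ is negligible. The second statement follows because $fe=\int f(x)\,e\,\delta_{S_xM}\,dx$, and $J=0$ on the conormal bundle of a fibre.

For (iii) write
\[
\K=\frac1{2\pi\hbar}\int\hat\psi(\tau)\K_\tau\,d\tau,\qquad \K_\tau=\int\eta(s)e^{i\tau s/\hbar}\,\U_s\,ds .
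\]
We have $\U_s=e^{-isP/\hbar}$, where $P$ is a semiclassical differential operator with principal symbol $\omega$. Integration by parts in $s$ shows that $(P-\tau)^N\K_\tau=O(\hbar^N)$ on every Sobolev space. If $\supp b$ misses the set in (iii), then $|\omega-\tau|\geq c\langle\zeta\rangle$ on $\supp b$ for $\tau\in\supp\hat\psi$. Up to a negligible error $\Op(b)$ then factors as an operator of order $-N$ times $(P-\tau)^N$. Since $N$ is arbitrary, (iii) follows.
\end{proof}

\section{Decay of $R_{t,\lambda}$}

The aim of this section is to show that the averages gain almost $d/2$ derivatives, with a constant which decays exponentially in the radius. We first show that only a small neighbourhood of $\{\rho=0\}$ contributes to \eqref{factor}. For $m\in\mathbb R$ let
\[
q_m=\frac{Q-m\kappa^2\jo^2}{\rho^2+\kappa^2\jo^2},\qquad\Omega_m=\{q_m\geq0\}.
\]
With $\langle\zeta\rangle^2=\rho^2+\jo^2$, the function $q_m$ depends only on $(J,J')/\langle\zeta\rangle$, and its derivatives of order $j$ in that variable are $O(\kappa^{-j})$. So $q_m$ is a symbol.

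\begin{lemma}\label{prop}
For each $m\neq0$ there is $c_m>0$ with the following property. If $u$ is carried by $\Omega_m$, $t\geq2$ and $t=O(\log\lambda)$, then $\U_tu$ is carried by $\{q_m\geq c_m\}$.
\end{lemma}

\begin{proof}
Let $1\leq s\leq2$. By \eqref{Qdot} we have $Q\circ\Phi_s\geq Q+c\rho^2$, while $\rho\circ\Phi_s$ is comparable to $\rho$. Consider a point of $\Omega_m$. If $\rho^2<|m|\kappa^2\jo^2$ there, then $|Q|<|m|\kappa^2\jo^2/2$. This forces $m<0$ and $Q-m\kappa^2\jo^2\geq|m|\kappa^2\jo^2/2$. Otherwise $\rho^2$ is comparable to $\rho^2+\kappa^2\jo^2$. In both cases we obtain, for some $c_m>0$,
\begin{equation}\label{invariant}
\Phi_s(\Omega_m)\subset\{q_m\geq c_m\},\qquad1\leq s\leq2 .
\end{equation}

Let $B=\Op(\vartheta(q_m))$, where $\vartheta$ is smooth, equal to $1$ on $(-\infty,0]$, and equal to $0$ on $[c_m/2,\infty)$. By \eqref{invariant}, $B\U_1u$ is negligible and $B\U_1(1-B)$ is smoothing of size $O(\hbar^\infty)$. Hence for every $N$
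\[
\|B\U_{k+1}u\|_{H^N_\hbar}\leq C_N\|B\U_ku\|_{H^N_\hbar}+O(\hbar^\infty)\|\U_ku\|_{H^{-N}_\hbar}.
\]
For $k=O(\log\lambda)$ the factor $C_N^k$ is at most a power of $\lambda$, and so $B\U_ku$ is negligible. Now write $t=k+s$ with $k\geq1$ an integer and $1\leq s\leq2$. Then $\U_tu$ differs negligibly from $\U_s(1-B)\U_ku$, which is carried by $\Phi_s(\Omega_m)$.
\end{proof}

We call a symbol \emph{central} if it is supported in $\{\rho\leq C\kappa,\ C^{-1}\leq|\omega|\leq C\}$ for some $C$. The gain of derivatives comes from the fact that a function pulled back from $M$ has little mass in this region.

\begin{lemma}\label{fibre}
If $b$ is central and $e$ is a smooth section of $E$, then
\[
\|\Op(b)(fe)\|_{L^2(SM)}\leq C\kappa^{d/2}\|f\|_{L^2(M)}.
\]
\end{lemma}

\begin{proof}
Work in local coordinates $(x,v)$ adapted to $\pi$. Up to negligible errors, $\Op(b)(fe)(\cdot,v)=\Op(b_v)f$, where the $b_v(x,\xi)$ form a bounded family of symbols on $T^*M$, supported where $D\pi|_v^t\xi\in\supp b$. Likewise $\Op(b_v)^*\Op(b_v)=\Op(b'_v)$, where $b'_v$ has the same properties. At $D\pi|_v^t\xi$ we have $\omega=\xi(v)$, and $\rho$ is the norm of the restriction of $\xi$ to $v^\perp$. So for fixed $(x,\xi)$ the relevant $v$ lie in two caps of radius $O(\kappa)$. Therefore $\kappa^{-d}\int b'_v\,dv$ is a symbol, and the lemma follows from the $L^2$ boundedness of its quantisation.
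\end{proof}

The decay in $t$ comes from the uncertainty principle.

\begin{lemma}\label{uncert}
Let Assumption~\ref{pinch} hold. There is $c_*>0$, depending only on $(M,g)$, such that for central $b$, $b'$ and $0\leq t\leq c_*\log\lambda$
\[
\|\Op(b')\,\U_t\,\Op(b)\|_{L^2\to L^2}\leq C\lambda^{d\epsilon}e^{(ah-\beta)t}.
\]
\end{lemma}

\begin{proof}
Let $u=\Op(b)u_0$ and $w=\Op(b')^*w_0$, where $u_0$ and $w_0$ have norm one. We must estimate $\langle\U_tu,w\rangle$.

Put $\ell=\hbar/\kappa$. Fix a connection on $E$ and finitely many vector fields $W_i$ which are tangent to $\HH$ and span it. The symbol of $\hbar\nabla_{W_i}$ is $O(\kappa)$ on $\supp b$, and the lower order terms in the composition with $\Op(b)$ are $O(\hbar/\kappa)=O(\kappa)$. So $\ell\nabla_{W_i}\Op(b)$ again has a central symbol. It follows that the function
\[
|u|_*=\sum_{k=0}^d\ \sum_{i_1,\dots,i_k}\ell^k\,|\nabla_{W_{i_1}}\cdots\nabla_{W_{i_k}}u|
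\]
is bounded in $L^2$, and so is $|w|_*$.

Take a partition of unity $\sum\vartheta_j^2=1$ adapted to balls $B_j\subset SM$ of radius $\hbar^{1/4}$ and bounded overlap. Fix one ball, with centre $\phi_ty$, and let $\sigma_i\geq1$ be the singular values of $D\phi_t$ on $\HH_y$ introduced above. By the singular value decomposition in the symplectic group there are orthonormal vectors spanning a Lagrangian subspace of $\HH_{\phi_ty}$, the $i$th of which is mapped by $D\phi_{-t}$ to a vector of length $\sigma_i^{-1}$. Choose Darboux coordinates $(q,p,z)$, with $\alpha=dz-p\cdot dq$, in which these vectors are the $\partial_{p_i}$ at the centre. Such charts can be taken from a bounded family, by composing the charts of a finite Darboux atlas with translations and automorphisms of the Heisenberg group. In these coordinates $X=\partial_z$, the Liouville measure is a constant multiple of Lebesgue measure, and $\HH$ is spanned by the fields $\partial_{p_i}$ and $Z_i=\partial_{q_i}+p_i\partial_z$.

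Using an orthonormal frame of $E$, regard $F=\vartheta_j\U_tu$ and $G=\vartheta_jw$ as vector valued functions on $\mathbb R^{2d+1}$, and let
\[
D_1=\prod_{i=1}^d(1+\ell\sigma_i\partial_{p_i}),\qquad D_2=\prod_{i=1}^d(1+\ell Z_i).
\]
The vector field $\sigma_i(\phi_{-t})_*\partial_{p_i}$ is tangent to $\HH$ and has length one at $y$. The matrix $\wedge^{ad}D\phi_t$ has norm $\Lambda_t(y)^a$ at $y$. The numbers $\sigma_i$, and the derivatives up to order $d$ of these two objects, are $O(e^{Ct})$. Choose $c_*$ so small that all these factors, including the Lipschitz constant of $\phi_{-t}$, are $O(\hbar^{-1/8})$. Then on $\phi_{-t}B_j$ the vector fields are $O(1)$ and the matrix is $O(\Lambda_t(y)^a)$. Since $\ell\leq\hbar^{1/2}$, derivatives which fall on their coefficients or on $\vartheta_j$ contribute bounded factors. Thus on $B_j$
\begin{equation}\label{D12}
|D_1F|\leq C\Lambda_t(y)^a\,|u|_*\circ\phi_{-t},\qquad|D_2G|\leq C|w|_* .
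\end{equation}

Now take the Fourier transform in $(q,z)$, with dual variables $(\xi,\tau)$. Because $b'$ is central, the part of $G$ with $|\tau|\leq c/\hbar$ is negligible for a small $c>0$. For fixed $(\xi,\tau)$ the operator $(D_1^*)^{-1}D_2^{-1}$ on $L^2(dp)$ is the product of a Fourier multiplier and multiplication by $\prod_i(1+i\ell(\xi_i+\tau p_i))^{-1}$. Its Hilbert--Schmidt norm is therefore
\[
C\prod_{i=1}^d(\ell\sigma_i)^{-1/2}(\ell|\tau|)^{-1/2}.
\]
Since $\hbar/\ell^2=\lambda^{2\epsilon}$, this is at most $C\lambda^{d\epsilon}\Lambda_t(y)^{-1/2}$ when $|\tau|\geq c/\hbar$. Together with \eqref{D12} this gives
\[
|\langle F,G\rangle|\leq C\lambda^{d\epsilon}\Lambda_t(y)^{a-1/2}\,\big\||u|_*\big\|_{L^2(\phi_{-t}B_j)}\,\big\||w|_*\big\|_{L^2(B_j)}+O(\hbar^\infty).
\]
We finish by applying \eqref{beta} and summing over $j$ with the Cauchy--Schwarz inequality.
\end{proof}

Combining the three lemmas gives the estimate on which the rest of the positive theory depends.

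\begin{theorem}\label{decay}
Let Assumption~\ref{pinch} hold, and let $L,\epsilon_0>0$. For large $\lambda$ and $3\leq t\leq L\log\lambda$
\begin{equation}\label{L2}
\|R_{t,\lambda}f\|_{L^2}\leq C\lambda^{-d/2+\epsilon_0}e^{(ah-\beta)t}\|f\|_{L^2}.
\end{equation}
In the same range, uniformly for $\mu$ in any bounded family of leaves,
\begin{equation}\label{leafest}
|\langle\K\U_t\mu,f\varsigma\rangle|\leq C\lambda^ne^{(ah-\beta)t}\|f\|_{L^2}.
\end{equation}
\end{theorem}

\begin{remark}
The constant $L$ is arbitrary, and the power of $\lambda$ in \eqref{leafest} does not depend on it. So the factor $e^{-\beta t}$ can be made to beat any power of $\lambda$. This will let us treat all larger radii at once, without using a rate of mixing.
\end{remark}

\begin{proof}
Let $f$ and $f_1$ be real with norm one in $L^2(M)$. Let $\mu$ be either a leaf from the bounded family or the section $f_1e_0$, and put $u_t=\K\U_t\mu$. By \eqref{factor} it is enough to estimate $\langle u_t,f\varsigma\rangle$. Lemma~\ref{carry} shows that $\mu$ is carried by $\{Q\geq0\}\subset\Omega_{-1}$. Hence by Lemma~\ref{prop}, $u_t$ is carried by $\{q_{-1}\geq c\}$ for $3\leq t\leq L\log\lambda$, where $c=c_{-1}$.

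Let $A=(2/c)^{1/2}$. Take a symbol $b$ equal to $1$ near $\{\rho\leq A\kappa\jo\}$ and supported in $\{\rho\leq2A\kappa\jo\}$. Take $\vartheta\in C_c^\infty(\mathbb R\setminus0)$ equal to $1$ near $\{1/3\leq|\omega|\leq3\}$. Set
\[
\Pi=\Op(b),\qquad\Pi'=\Op(\vartheta(\omega)b),\qquad N(t)=\|\Pi'u_t\|_{L^2}.
\]
The symbol of $\Pi'$ is central, and $(\Pi-\Pi')u_t$ is negligible by Lemma~\ref{carry}(iii). The remaining part $(1-\Pi)u_t$ is carried by $\{q_{-1}\geq c,\ \rho\geq A\kappa\jo\}$. By the choice of $A$ this shows that
\begin{equation}\label{escape}
(1-\Pi)u_t\ \text{ is carried by }\ \Omega_1\cap\{q_0\geq c/2\}.
\end{equation}

We first check that this part does not contribute to the pairing. Let $b_1$ be a smooth function of $q_0$ which is $1$ for $q_0\geq c/3$ and $0$ for $q_0\leq c/4$. Then $\Op(1-b_1)(1-\Pi)u_t$ is negligible by \eqref{escape}, and $\Op(b_1)^*(f\varsigma)$ is negligible by Lemma~\ref{carry}(ii). So, if $b_2$ is a central symbol equal to $1$ near the support of $\vartheta(\omega)b$, Lemma~\ref{fibre} gives
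\begin{equation}\label{end}
|\langle u_t,f\varsigma\rangle|=|\langle\Pi'u_t,\Op(b_2)^*(f\varsigma)\rangle|+O(\hbar^\infty)\leq C\kappa^{d/2}N(t)+O(\hbar^\infty).
\end{equation}

Next we check that this part does not return to the central region. By \eqref{Qdot}, $Q$ grows exponentially once it is positive. So a fixed time $T_0$ of the flow maps $\Omega_1$ into $\Omega_{4A^2}$, and this set is disjoint from $\supp b$. By \eqref{escape} and Lemma~\ref{prop}, $\Pi'\U_s(1-\Pi)u_t$ is negligible when $T_0+2\leq s\leq c_*\log\lambda$. For such $s$ the section $\Pi'u_{t+s}$ thus differs negligibly from $\Pi'\U_s\Op(b_2)\Pi'u_t$, and Lemma~\ref{uncert} gives
\begin{equation}\label{step}
N(t+s)\leq C\lambda^{d\epsilon}e^{(ah-\beta)s}N(t)+O(\hbar^\infty).
\end{equation}

For bounded $s$ the operator $\U_{-s}\Pi'\U_s$ has a central symbol, and the norms $\|k_\lambda\|_{L^1}$ are bounded. So for $3\leq t\leq T_0+5$ we have $N(t)\leq CN_0$, where $N_0$ is as follows. If $\mu=f_1e_0$, then $N_0=\kappa^{d/2}$ by Lemma~\ref{fibre}. If $\mu$ is a leaf, then $N_0=\lambda^{n-1/2}$, since an operator with compactly supported symbol on a manifold of dimension $2n-1$ maps measures to $L^2$ with norm $O(\lambda^{n-1/2})$.

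For larger $t\leq L\log\lambda$ divide $[3,t]$ into at most $L/c_*+1$ intervals whose lengths lie between $T_0+2$ and $c_*\log\lambda$. Applying \eqref{step} on each of them, and then \eqref{end}, we find
\[
|\langle u_t,f\varsigma\rangle|\leq C\kappa^{d/2}N_0\,\lambda^{d\epsilon(L/c_*+1)}e^{(ah-\beta)t}.
\]
The errors $O(\hbar^\infty)$ have been absorbed, which is possible because $t\leq L\log\lambda$. Since $c_*$ does not depend on $\epsilon$, both estimates follow on taking $\epsilon$ small.
\end{proof}

\section{Application to pointwise convergence}

We can now state our first main result.

\begin{theorem}\label{mainthm}
Let Assumptions~\ref{basic} and \ref{pinch} hold, and let $n/(n-1)<p\leq\infty$. Then for every Borel function $f\in L^p(M)$
\begin{equation}\label{maximal}
\Big\|\sup_{t>0}\A_t|f|\Big\|_{L^p}\leq C_p\|f\|_{L^p},
\end{equation}
and
\[
\lim_{t\to\infty}\A_tf(x)=\int_Mf\,dm_a\quad\text{for almost every }x\in M .
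\]
\end{theorem}

\begin{remark}
The range of $p$ is optimal for every metric, by Stein's example. Let $r$ be the distance to a point $y_0$, and let $f=r^{1-n}/\log(1/r)$ near $y_0$ and $f=0$ elsewhere. Then $f\in L^{n/(n-1)}$, but $\A_tf(x)=\infty$ whenever the sphere passes through a lift of $y_0$. For each $x$ this happens along a sequence $t\to\infty$.
\end{remark}

The proof uses a dyadic decomposition in the frequency dual to $t$. For $T\geq4$ define
\[
M_{T,\lambda}f=\sup_{T\leq t\leq T+1}e^{-aht}|R_{t,\lambda}f|,\qquad M^\infty_{T,\lambda}f=\sup_{t\geq T}e^{-aht}|R_{t,\lambda}f| .
\]
By Lemma~\ref{shell} both operators have norm $O(1)$ on $L^\infty$ and norm $O(\lambda)$ from $L^1$ to $L^\infty$. On an interval of length one we have
\begin{equation}\label{sobolev}
\sup|F|\leq C\lambda^{1/p}\big(\|F\|_{L^p}+\lambda^{-1}\|F'\|_{L^p}\big).
\end{equation}
Also $\lambda^{-1}\partial_tR_{t,\lambda}$ is a combination, with bounded coefficients, of two operators of the form \eqref{kernel}. Therefore \eqref{L2} implies that for any $L,\epsilon_0>0$ and $4\leq T\leq L\log\lambda$
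\begin{equation}\label{M2}
\|M_{T,\lambda}f\|_{L^2}\leq C\lambda^{1-n/2+\epsilon_0}e^{-\beta T}\|f\|_{L^2}.
\end{equation}
We need two more lemmas, in both of which Assumption~\ref{pinch} is in force and $\lambda$ is large. The first deals with the radii not covered by \eqref{M2}.

\begin{lemma}\label{tail}
If $L>0$ and $T\geq L\log\lambda+2$, then $\|M^\infty_{T,\lambda}f\|_{L^\infty}\leq C_L\lambda^{n-\beta L}\|f\|_{L^2}$.
\end{lemma}

\begin{proof}
Write $t=r+L\log\lambda$ with $r\geq2$. The section $\U_r\mu_x$ is supported on the projection to $SM$ of the outer unit normals to the sphere of radius $r$ about $x$. If $a=1$ it is the current of integration over this submanifold, and if $a=0$ it is $\Theta^{-1}$ times the area measure of the sphere. The submanifold is Legendrian, and $Q\geq0$ on its tangent spaces by \eqref{Qdot}.

Cut the sphere with a $\Gamma$-periodic partition of unity on $\widetilde M$ whose supports have diameter at most one, and choose a point $y_j$ in each nonempty piece. Lemma~\ref{smooth} shows that
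\[
\U_r\mu_x=\sum_j\Theta(x,y_j)^{a-1}\mu_j,
\]
where the $\mu_j$ belong to a bounded family of leaves which does not depend on $x$ or $r$. The unit balls about the $y_j$ have bounded overlap, and so by Lemmas~\ref{smooth} and \ref{shell}
\[
\sum_j\Theta(x,y_j)^{a-1}\leq C\int_{r-1}^{r+1}R_s1(x)\,ds\leq Ce^{ahr}.
\]
Now apply \eqref{leafest} at time $L\log\lambda$ to each $\mu_j$. By \eqref{factor} this gives $|R_{t,\lambda}f(x)|\leq Ce^{aht}\lambda^{n-\beta L}\|f\|_{L^2}$.
\end{proof}

When $n=2$ the estimate \eqref{M2} gains nothing for small $T$, and the second lemma fills this gap. We use the decoupling theorem for the cone \cite[Theorem 1.2]{BD} in the following form. Divide the $O(\lambda\theta^2)$-neighbourhood of
\[
\mathcal C=\{\tau(1,v):\ \lambda/2\leq|\tau|\leq2\lambda,\ v\in S^1\}\subset\mathbb R^3
\]
into $O(1/\theta)$ plates of bounded overlap, lying over arcs of length about $\theta$. If $\hat F_\nu$ is supported in the $\nu$th plate, then for every $\epsilon_0>0$
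\begin{equation}\label{BD}
\Big\|\sum_\nu F_\nu\Big\|_{L^6}\leq C\theta^{-\epsilon_0}\Big(\sum_\nu\|F_\nu\|_{L^6}^2\Big)^{1/2}\leq C\theta^{-1/3-\epsilon_0}\Big(\sum_\nu\|F_\nu\|_{L^6}^6\Big)^{1/6}.
\end{equation}

\begin{lemma}\label{surface}
Let $n=2$. There is $C_0\geq1$ such that for every $\epsilon_0>0$ and $4\leq T\leq\log\lambda$
\[
\|M_{T,\lambda}f\|_{L^6}\leq Ce^{C_0T}\lambda^{-1/30+\epsilon_0}\|f\|_{L^6}.
\]
\end{lemma}

\begin{proof}
Let $\theta=\lambda^{-1/10}$ and
\[
u(t,x)=R_{t,\lambda}f(x)=\int_{\widetilde M}k_\lambda(\dist(x,y)-t)\,\Theta(x,y)^{a-1}f(y)\,dy .
\]
Take a partition of unity $\vartheta_B$ on $[T,T+1]\times M$ adapted to cubes $B$ of side $\theta^3$ and bounded overlap. On each cube use normal coordinates about its spatial centre $x_B$, and let $v_B(y)$ be the unit vector at $x_B$ which points to $y$. By Lemma~\ref{smooth}, $\partial_x\dist(x,y)=-v_B(y)+O(\theta^3)$ on $B$.

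Write $\lambda\psi(\lambda s)$ as a superposition of the functions $e^{i\tau s}$ with $\lambda/2\leq|\tau|\leq2\lambda$. For fixed $y$ and $\tau$ the resulting integrand of $\vartheta_Bu$ is $\Theta(x_B,y)^{a-1}f(y)$, times a plane wave of frequency $-\tau(1,v_B(y))$, times a function supported in $B$ whose derivatives of order $j$ are $O((\lambda\theta^3)^j)$. Here we have used Lemma~\ref{smooth} again. Its Fourier transform is therefore concentrated within distance $\lambda\theta^2$ of that frequency, up to rapidly decreasing errors of size $O(\lambda^{-\infty})$. By \eqref{shellest} these errors total $O(\lambda^{-\infty})\|f\|_{L^1}$, and we ignore them.

Let $P_\nu$ be smooth Fourier multipliers adapted to the plates, with kernels bounded in $L^1$, whose sum is $1$ on the $\lambda\theta^2$-neighbourhood of $\mathcal C$. Put $u_{B,\nu}=P_\nu(\vartheta_Bu)$, so that $\vartheta_Bu=\sum_\nu u_{B,\nu}$. By Plancherel's theorem and \eqref{L2}
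\[
\Big(\sum_{B,\nu}\|u_{B,\nu}\|_{L^2}^2\Big)^{1/2}\leq Ce^{C_0T}\lambda^{-1/2+\epsilon_0}\|f\|_{L^2}.
\]
Only those $y$ for which $v_B(y)$ lies in an arc of length $O(\theta)$ contribute to $u_{B,\nu}$. Seen from any point of $B$ these $y$ still lie in a sector of angle $O(\theta)$. Integrating in polar coordinates we get
\[
\sup_{B,\nu}\|u_{B,\nu}\|_{L^\infty}\leq Ce^{C_0T}\theta\,\|f\|_{L^\infty}.
\]
Interpolation for the linear map $f\mapsto(u_{B,\nu})$ now gives
\[
\Big(\sum_{B,\nu}\|u_{B,\nu}\|_{L^6}^6\Big)^{1/6}\leq Ce^{C_0T}\lambda^{-1/6+\epsilon_0/3}\theta^{2/3}\|f\|_{L^6}.
\]
We apply \eqref{BD} on each cube and sum the sixth powers to obtain
\[
\|u\|_{L^6([T,T+1]\times M)}\leq Ce^{C_0T}\lambda^{-1/6+\epsilon_0}\theta^{1/3}\|f\|_{L^6}.
\]
The same bound holds for $\lambda^{-1}\partial_tu$, and so the lemma follows from \eqref{sobolev}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
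We begin with \eqref{maximal} for continuous $f\geq0$. It is trivial for $p=\infty$, and so by interpolation we may assume that $p\leq2$ if $n\geq3$, and $p\leq6$ if $n=2$. On a closed manifold the maximal function over geodesic spheres whose radii are at most a fixed number less than the injectivity radius is bounded on $L^p$ for $p>n/(n-1)$ \cite{SoggeStein,Sogge}. This covers $t\leq4$. By Lemma~\ref{shell} it remains to bound $\sup_{t\geq4}e^{-aht}R_tf$.

Choose an even real $\varphi\in\mathcal S(\mathbb R)$ with $\hat\varphi=1$ on $[-1,1]$ and $\supp\hat\varphi\subset[-2,2]$. In \eqref{kernel} take $\psi(s)=\varphi(s)-\varphi(s/2)/2$, and take $\eta=1$ near $0$. Then
\[
R_tf=\int\eta(s)\varphi(s)R_{t+s}f\,ds+\sum_{\lambda=2,4,8,\dots}R_{t,\lambda}f .
\]
The first term, and any fixed number of the others, are controlled by \eqref{shellest}. So it suffices to show that the norm of $M^\infty_{4,\lambda}$ on $L^p$ is $O(\lambda^{-\delta})$ for some $\delta>0$.

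Interpolate Lemma~\ref{tail} with the bound $O(\lambda)$ from $L^1$ to $L^\infty$. Since $p>1$, for $L$ large enough this gives the required estimate for the radii $t\geq L\log\lambda+2$. The other radii are covered by $O(\log\lambda)$ unit intervals, and so it is enough to show that each corresponding $M_{T,\lambda}$ has norm $O(\lambda^{-\delta})$.

If $n\geq3$ we interpolate \eqref{M2} with the bound $O(\lambda)$ on $L^1$. The result is $O(\lambda^{1-n(1-1/p)+\epsilon_0})$, and the exponent is negative for small $\epsilon_0$ because $p>n/(n-1)$. If $n=2$ there are two cases. When $T\geq(\log\lambda)/(60C_0)$, the right side of \eqref{M2} contains a negative power of $\lambda$ for small $\epsilon_0$, and we interpolate with the bound on $L^\infty$. For smaller $T$, Lemma~\ref{surface} gives the bound $O(\lambda^{-1/60+\epsilon_0})$ on $L^6$. We interpolate this with the bound $O(\lambda^{\epsilon_0})$ on $L^2$, using $p>2$ and taking $\epsilon_0$ small.

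This proves \eqref{maximal} for continuous functions. It extends by monotone convergence to nonnegative lower semicontinuous functions. It then extends to every Borel $f\in L^p$, since $|f|$ has lower semicontinuous majorants with norm arbitrarily close to $\|f\|_{L^p}$. In particular, for almost every $x$ the averages $\A_tf(x)$ are defined for all $t$.

For the convergence we may take $p<\infty$. If $f'$ is continuous, then by Lemma~\ref{shell}
\[
\limsup_{t\to\infty}\Big|\A_tf-\int f\,dm_a\Big|\leq\sup_{t>0}\A_t|f-f'|+C\|f-f'\|_{L^1}.
\]
By \eqref{maximal} the right side tends to zero in $L^p$ as $f'\to f$ in $L^p$. So the left side vanishes almost everywhere.
\end{proof}

\section{Failure of convergence without pinching}

From now on $a=1$, and Assumption~\ref{pinch} is dropped. Spheres with nearby centres become almost identical after travelling along a very unstable geodesic. A single thin set can then be seen by all of them, and this is the source of our second main result.

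\begin{theorem}\label{failthm}
Let Assumption~\ref{basic} hold, and let $\chi_-$ be the smallest positive Lyapunov exponent of some closed geodesic. If $1\leq p<\chi_-/h$, then there is a nonnegative $f\in L^p(M)$ whose area averages satisfy
\[
\limsup_{t\to\infty}\A_tf(x)=\infty\quad\text{for every }x\in M .
\]
\end{theorem}

\begin{proof}
Fix $ph<\chi_1<\chi_2<\chi_-$. Let $T\mapsto x_T$ be a unit speed lift of the closed geodesic to $\widetilde M$, and let $B_T$ be the unit ball about $x_T$. We claim that for each $x\in\widetilde M$
\begin{equation}\label{angle}
\big|\nabla_y\big(\dist(x,y)-\dist(x_0,y)\big)\big|\leq C_xe^{-\chi_2T}
\end{equation}
for $y\in B_T$ and large $T$.

Let $z$ lie on the segment from $x_0$ to $x$, and consider the geodesic from $y$ to $z$. Its endpoints are at bounded distance from the lifted closed geodesic. Given $\delta>0$, it is therefore $\delta$-close in $SM$ to the reversed periodic orbit, except during two intervals of bounded length at its ends. After a bounded time the image under the flow of the vertical subspace at $y$ is also $\delta$-close to the unstable subspace. The reversed orbit has the same Lyapunov exponents. So there is $s>0$ such that along it $D\phi_s$ expands every unstable vector by a factor greater than $2e^{\chi_2s}$. For small $\delta$, the factor is at least $e^{\chi_2s}$ at all $\delta$-close points and subspaces.

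Iterating, and using that $|J'|\leq C|J|$ after time one, we see that a normal Jacobi field with $J=0$ and $|J'|=1$ at $y$ has $|J|\geq C_x^{-1}e^{\chi_2T}$ at $z$. Thus as $z$ moves from $x_0$ to $x$, the direction from $y$ to $z$ turns through an angle $O(e^{-\chi_2T})$. This proves \eqref{angle}.

For integers $T\geq3$ let $P_T$ be the projection to $M$ of
\[
\{y\in B_T:\ |\dist(x_0,y)-T|\leq e^{-\chi_1T}\},
\]
and put $f=\sum_TTe^{hT}1_{P_T}$. The volume of $P_T$ is $O(e^{-\chi_1T})$, and so $f\in L^p$ because $ph<\chi_1$.

Fix $x$ and let $t=\dist(x,x_T)$, so that $|t-T|\leq\dist(x,x_0)$. The sphere of radius $t$ about $x$ passes through the centre of $B_T$, and by Lemma~\ref{smooth} the area of its intersection with $B_T$ is bounded below. By \eqref{angle}, each point $y$ of this intersection satisfies $|\dist(x_0,y)-T|\leq C_xe^{-\chi_2T}$. For large $T$ the intersection therefore projects into $P_T$. Lemma~\ref{shell} now gives $\A_tf(x)\geq cTe^{h(T-t)}$, which tends to infinity with $T$.
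\end{proof}

\begin{corollary}\label{cor}
\begin{enumerate}[(i)]
\item For every $1\leq p<\infty$, every closed hyperbolic manifold carries a smooth negatively curved metric for which the area averages of some $L^p$ function diverge at every point.
\item On a closed negatively curved surface, the area averages converge almost everywhere for all $f\in\bigcup_{p>2}L^p$ if $\chi<2h$, and they do not if $\chi>2h$.
\item This convergence holds on all closed surfaces with curvature in $(-4,-1]$. For every $k>2$ it fails on some closed surface with curvature in $[-k^2,-1]$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (i), take a simple closed geodesic and a tube about it of radius $r_0$. In the tube the hyperbolic metric is locally $g_{\mathbb H^d}+\cosh^2r\,dz^2$, where $r$ is the distance to the core. Given $k>1$ and a small $\delta>0$, choose an even function $w_0\in C_c^\infty(-r_0,r_0)$ with
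\[
|w_0|\leq\delta,\qquad-\delta\leq w_0''\leq k^2-1,\qquad w_0''(0)=k^2-1 .
\]
For example, take for $w_0''$ a very narrow bump at $0$ minus a wide bump with the same integral which vanishes near $0$. Replace $\cosh r$ by $w=\cosh r+w_0$. The new metric is smooth, and its curvature operator is diagonal with eigenvalues among $-w''/w$, $-(w'/w)\coth r$ and $-1$. It is therefore negatively curved. All the positive Lyapunov exponents of the core equal $(w''(0)/w(0))^{1/2}$, which tends to $k$ as $\delta\to0$. The metric tends uniformly to the hyperbolic one, and so $h$, which is the rate of volume growth, tends to $d$. Thus $\chi_-/h\to k/d$, and Theorem~\ref{failthm} applies when $k>pd$ and $\delta$ is small.

For (ii), the first half is Theorem~\ref{mainthm}. On a surface the positive Lyapunov exponent of an invariant measure is the integral of a continuous function, and the measures on closed orbits are dense among invariant measures \cite{Sigmund}. So $\chi$ is the supremum of the exponents of closed geodesics, and the second half follows from Theorem~\ref{failthm}.

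The first half of (iii) is also Theorem~\ref{mainthm}. For the second half apply the construction in (i) with $n=2$ and a parameter $k'\in(2,k)$. As $\delta\to0$ the curvature lies in $[-k'^2-o(1),-1+o(1)]$, and $\chi_-/h\to k'>2$. A slight rescaling gives the required surface.
\end{proof}

\section{Conclusion}

The two kinds of spherical average, which coincide on hyperbolic manifolds, behave differently once the curvature varies. For visual averages the pointwise ergodic theorem holds in the Euclidean range of exponents on every closed negatively curved manifold. For area averages it holds in that range under $1/4$-pinching, but no finite exponent works for all negatively curved metrics.

Our results do not determine the critical exponent of the area averages for every metric. On surfaces we have not decided whether the range $p>2$ is valid in the borderline case $\chi=2h$. In dimension three and higher there is a gap between the sufficient condition $\chi<2h$ and the necessary condition $\chi_-\leq nh/(n-1)$ supplied by Theorem~\ref{failthm}, and we do not claim that $1/4$ is the best pinching constant there.

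We also do not know whether each negatively curved metric admits some finite exponent above which the area averages converge almost everywhere. When $\chi>2h$ the estimate in Lemma~\ref{uncert} no longer compensates for the weight, and so an answer seems to require a different source of cancellation.

\end{document}
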